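\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{\bf No Cotype for $\ell_2\pt\ell_2\pt\ell_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the projective tensor product of three Hilbert spaces contains $\ell_\infty^k$ almost isometrically for every $k$. It therefore has no finite cotype, which answers a question attributed to Pisier. The same failure follows for any three infinite-dimensional spaces of nontrivial type. It was previously known for $\ell_{p_1}\pt\ell_{p_2}\pt\ell_{p_3}$ when $1/p_1+1/p_2+1/p_3\le 1$. We also show that two uniformly convex factors suffice. For every $1<p<2$ there is a quotient $Y$ of $\ell_p$ such that $\ell_2\pt Y$ has no finite cotype, and every separable Banach space is isomorphic to a complemented subspace of $W\pt W$ for some quotient $W$ of $\ell_p$.
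\end{abstract}

\section{Introduction}

Cotype measures how far a Banach space is from containing large cubes. By a theorem of Maurey and Pisier \cite{MP76}, a space has finite cotype exactly when it does not contain the spaces $\ell_\infty^k$ with uniformly bounded distortion. For most constructions of Banach spaces it is well understood how cotype passes from the ingredients to the result. The projective tensor product is a notable exception.

The classical results are positive. Tomczak-Jaegermann \cite{TJ74} proved that the trace class $S_1=\ell_2\pt\ell_2$ has cotype $2$. Pisier \cite{Pis92} proved that $L_p\pt L_q$ has cotype $\max\{p,q\}$ for $2\le p,q<\infty$. Neither argument extends to a third factor. Whether $\ell_2\pt\ell_2\pt\ell_2$ has any finite cotype is a long-standing question, usually attributed to Pisier (see \cite{BNR12,GPS17}). It is the most basic case of the problem, since this space is the predual of the bounded trilinear forms on Hilbert space.

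The main progress came from coding theory. Bri\"et, Naor and Regev \cite{BNR12} used the $3$-query locally decodable codes (LDCs) of Efremenko \cite{Efr09} to show that $\ell_{p_1}\pt\ell_{p_2}\pt\ell_{p_3}$ has no finite cotype if $1/p_1+1/p_2+1/p_3\le1$. The condition on the exponents is H\"older's inequality applied to the decoder, so shorter LDCs do not relax it. Three Hilbert spaces, for which the sum is $3/2$, lie well outside this range.

In this work we show that $\ell_2\pt\ell_2\pt\ell_2$ has no finite cotype. The construction is explicit and uses no LDC of subexponential length. A second construction, based on the same principle, handles products of two uniformly convex spaces.

\paragraph{Motivation and related works:}
Our construction resembles one in the lower bound for bounded approximate LDCs of Bri\"et, Dvir, Hu and Saraf \cite[Section~5]{BDHS14}, which builds on \cite{BRW08,BNR12}. They turn a code into a function $\rho$ from Gaussian space to positive semidefinite matrices of fixed trace. Decodability forces the first level Fourier coefficients $\E[w_a\rho(w)]$ to have large trace norm, and a cotype-like inequality for $S_1$ limits how many such coefficients there can be. Taken together, these coefficients form the tensor $\E[w\otimes\rho(w)]$, which lies in $\ell_2\pt S_1=\ell_2\pt\ell_2\pt\ell_2$. We use a tensor of the same form as a \emph{codeword}.

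For two factors, Bourgain and Pisier \cite{BP83} constructed a non-reflexive space with the Radon--Nikod\'ym property whose projective square contains $c_0$. In \cite{BNR12} it is shown that $\ell_p\pt X$ can fail to have finite cotype when $X$ has finite cotype, but their $X$ is itself a projective product and contains $\ell_1$. To our knowledge it was not known whether the product of two superreflexive spaces can fail to have finite cotype, or whether the product of two reflexive spaces can contain $c_0$. See \cite{DFS03} for a survey of permanence problems of this kind.

\subsection{Definitions and results}

All spaces are real. We write $|w|$ for the Euclidean norm of a vector and $\|A\|$ for the operator norm of a matrix. We write $\|\cdot\|_2$ for the Euclidean norm of the entries of a matrix or tensor, and $S_1^n$ for the $n\times n$ matrices with the trace norm.

\begin{define}[Projective tensor product]
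The space $X\pt Y$ is the completion of $X\otimes Y$ in the norm
$\|z\|_\pi=\inf\{\sum_j\|u_j\|\|v_j\| : z=\sum_j u_j\otimes v_j\}$.
\end{define}

We use the following standard facts \cite{Rya02}. The product is associative, and $\ell_2^n\pt\ell_2^n=S_1^n$. A bounded bilinear map on $X\times Y$ extends to a linear map on $X\pt Y$ with the same norm. Operators $A$ and $B$ induce an operator $A\otimes B$ of norm $\|A\|\|B\|$. In particular, the product of $1$-complemented subspaces is isometric to a $1$-complemented subspace of the product.

\begin{define}[Cotype]
Let $2\le q<\infty$. A space $Z$ has \emph{cotype $q$} with constant $C$ if, for all $k$ and all $z_1,\dots,z_k\in Z$,
\[
\Big(\sum_{i=1}^k\|z_i\|^q\Big)^{1/q}\le C\E_{x\in\{\pm1\}^k}\Big\|\sum_{i=1}^k x_iz_i\Big\|.
\]
It has \emph{finite cotype} if this holds for some $q$ and $C$.
\end{define}

If $Z$ has a subspace that is $K$-isomorphic to $\ell_\infty^k$, then $C\ge k^{1/q}/K$. Our main theorem provides such subspaces.

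\begin{thm}[Three Hilbert factors]\label{thm:three}
For every $k\ge1$ and $\eps>0$, the space $\ell_2\pt\ell_2\pt\ell_2$ has a subspace that is $(1+\eps)$-isomorphic to $\ell_\infty^k$. In particular, it has no finite cotype. Moreover, if $n\ge(4k^3)^k$, then $\ell_2^n\pt\ell_2^n\pt\ell_2^n$ has a subspace that is $800$-isomorphic to $\ell_\infty^k$.
\end{thm}

Thus the cotype $q$ constant of $\ell_2^n\pt\ell_2^n\pt\ell_2^n$ is $\Omega((\log n/\log\log n)^{1/q})$. The Hilbert case also removes the restriction on the exponents in \cite{BNR12}. Recall that a space has \emph{nontrivial type} if it does not contain the spaces $\ell_1^k$ uniformly.

\begin{cor}\label{cor:type}
If $X_1,X_2,X_3$ are infinite-dimensional and have nontrivial type, then $X_1\pt X_2\pt X_3$ has no finite cotype. This applies to $\ell_{p_1}\pt\ell_{p_2}\pt\ell_{p_3}$ for all $p_1,p_2,p_3\in(1,\infty)$.
\end{cor}

Some assumption is needed here, because $\ell_1\pt\ell_2\pt\ell_2=\ell_1(S_1)$ has cotype $2$.

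We turn to two factors. For $1<p<2$, every quotient of $\ell_p$ is uniformly convex and uniformly smooth. The next theorem shows that the result of \cite{TJ74} fails once one Hilbert factor is replaced by such a space, however close $p$ is to $2$.

\begin{thm}[One Hilbert factor]\label{thm:two}
For every $p\in(1,2)$ there is a quotient $Y$ of $\ell_p$ such that $\ell_2\pt Y$ has no finite cotype.
\end{thm}

If both factors may be quotients of $\ell_p$, then the finite cubes can be replaced by an arbitrary separable space.

\begin{thm}[Arbitrary separable spaces]\label{thm:universal}
Let $p\in(1,2)$ and $\eps>0$, and let $E$ be a separable Banach space. There is a quotient $W$ of $\ell_p$ such that $E$ is $(1+\eps)$-isomorphic to a $(1+\eps)$-complemented subspace of $W\pt W$.
\end{thm}

Taking $E=c_0$ gives a uniformly convex space whose projective square is not weakly sequentially complete and does not have the Radon--Nikod\'ym property. We do not settle the other well-known question of Pisier in this area, namely whether $\ell_p\pt\ell_q$ itself has finite cotype for $p\in(1,2)$ and $q\in(1,2]$.

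\subsection{Techniques}

We sketch the idea behind each proof.

\paragraph{Nearly linear codes:}
Suppose that a function $F$ maps messages $x\in\{\pm1\}^k$ to the unit ball of $Z$, and that each bit $x_i$ can be read from $F(x)$ by a bounded functional. Then the first level Fourier coefficients of $F$ are large. They need not span a cube, because $F$ has other coefficients as well. In \cite{BNR12} these are removed at a cost that is logarithmic in the dimension, which is why a code of subexponential length is required. We instead construct functions whose other coefficients are negligible to begin with. The length of the code then plays no role.

\paragraph{Proof for three Hilbert factors:}
We store the bits of $x$ in $k$ separate registers of a density matrix. The basis in which they are stored depends on a random \emph{key} $w\in\R^m$, and the key is placed in the remaining Hilbert factor. Anticommuting matrices make it possible to read one bit by an observable that is \emph{linear} in $w$. Reading a product of several bits takes an observable of higher degree in $w$, and this observable is nearly orthogonal to all linear functions of $w$. The tensor retains only the linear part, so the higher Fourier levels disappear as $m\to\infty$. The ingredients are classical: the density matrix is a Riesz product, and the observables are those used by Tsirelson \cite{Tsi87}.

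\paragraph{Proof for one Hilbert factor:}
The identity tensor equals $\sum_j b_j\otimes b_j$ for every orthonormal basis $(b_j)$. We assign a different basis to each message, and the resulting codeword is exactly linear in $x$. If the bases are nearly unbiased, then the decoders are bounded on $\ell_p$ for $p<2$. Unbiased bases are used to hide information in a similar way in \cite{DHL04}.

\paragraph{Proof for arbitrary separable spaces:}
We repeat the previous construction in dimensions $2N,4N,8N,\dots$ and force the resulting embeddings to converge. The device for this, which makes the difference of two consecutive normalized traces small in the projective norm, comes from the counterexamples to the approximation problem of Enflo \cite{Enf73} and Davie \cite{Dav73}.

\medskip
\noindent{\bf Organization:} Section~\ref{sec:codes} reduces the construction of cubes to the construction of nearly linear codes. Section~\ref{sec:three} proves Theorem~\ref{thm:three} and Corollary~\ref{cor:type}. Sections~\ref{sec:two} and~\ref{sec:universal} prove Theorems~\ref{thm:two} and~\ref{thm:universal}.

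\section{Nearly linear codes}\label{sec:codes}

This section isolates the property that we will need from our codes.

\begin{define}[Nearly linear code]
Let $Z$ be a normed space, $\alpha>0$ and $\eps\ge0$. An \emph{$(\alpha,\eps)$-linear code} of dimension $k$ in $Z$ consists of a function $F:\{\pm1\}^k\to Z$, vectors $z_1,\dots,z_k\in Z$ and functionals $T_1,\dots,T_k\in Z^*$ such that:
\begin{enumerate}
\item $\|F(x)\|\le1$ for every $x$.
\item $\|T_i\|\le1$ and $T_i(z_j)=\alpha\delta_{ij}$ for all $i,j$.
\item $\|F(x)-\sum_i x_iz_i\|\le\eps$ for every $x$.
\end{enumerate}
\end{define}

\begin{lem}\label{lem:cube}
The vectors $z_i$ of an $(\alpha,\eps)$-linear code satisfy
\[
\alpha\|a\|_\infty\le\Big\|\sum_{i=1}^k a_iz_i\Big\|\le(1+\eps)\|a\|_\infty\qquad\text{for all }a\in\R^k.
\]
\end{lem}

\begin{proof}
For the lower bound, apply $T_i$ with $|a_i|$ maximal. Conditions 1 and 3 give the upper bound for $a\in\{\pm1\}^k$. It extends to $[-1,1]^k$ by convexity and to $\R^k$ by homogeneity.
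\end{proof}

\section{Cubes in the Product of Three Hilbert Spaces}\label{sec:three}

In this section we construct nearly linear codes in $\ell_2^m\pt S_1^n=\ell_2^m\pt\ell_2^n\pt\ell_2^n$.

\subsection{Preliminaries and warm-up}

Consider first a code in $S_1$ alone. Let $\sigma_z=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and encode $x$ by the matrix $\bigotimes_{i=1}^k(I+x_i\sigma_z)/2$. This matrix has trace norm $1$, and $x_i$ is read by applying $\sigma_z$ to the $i$'th register. Conditions 1 and 2 therefore hold, with $z_i$ the first level Fourier coefficients. Condition 3 fails badly, since all $2^k$ Fourier coefficients have trace norm $1$. We will repair this by replacing $\sigma_z$ with a matrix that depends on a key.

\begin{define}[Keyed observable]
An \emph{$\alpha$-observable} with parameters $(m,N)$ is a linear map $\gamma$ from $\R^m$ to the symmetric $N\times N$ matrices such that, for all $w,w'\in\R^m$,
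\[
\|\gamma(w)\|\le|w|,\qquad \tr\gamma(w)=0,\qquad \tr\big(\gamma(w)\gamma(w')\big)=\alpha N\ip{w}{w'}.
\]
\end{define}

These conditions imply $\alpha\le1$. We need two standard examples. The second is the familiar Euclidean section of the operator norm from \cite{FLM77}.

\begin{lem}\label{lem:obs}
For every $m$ there is a $1$-observable with $N=2^m$. For every $m\ge16$ there is a $\frac1{400}$-observable with $N=2m$.
\end{lem}

\begin{proof}
Let $\sigma_x=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\gamma_a=\sigma_z^{\otimes(a-1)}\otimes\sigma_x\otimes I^{\otimes(m-a)}$ for $a\in[m]$. These matrices are symmetric and traceless, they square to the identity, and they pairwise anticommute. Hence $\gamma(w)=\sum_a w_a\gamma_a$ satisfies $\gamma(w)\gamma(w')+\gamma(w')\gamma(w)=2\ip{w}{w'}I$. This proves the first statement.

For the second, recall that a standard Gaussian $r\times s$ matrix with $r\ge s$ has largest singular value at most $\sqrt r+\sqrt s+t$ and smallest singular value at least $\sqrt r-\sqrt s-t$, each except with probability $e^{-t^2/2}$ \cite[Theorem~II.13]{DS01}. Let $G(w)=\sum_a w_aG_a$, where $G_1,\dots,G_m$ are independent standard Gaussian $m\times m$ matrices. Take $t=3\sqrt m$ and a union bound over a $\frac12$-net of the sphere of size at most $5^m$. Except with probability $5^me^{-9m/2}$, we get $\|G(w)\|\le10\sqrt m\,|w|$ for all $w$. Next, view $G$ as an $m^2\times m$ matrix and take $t=m/4$. Except with probability $e^{-8}$, we get $\|G(w)\|_2\ge m|w|/2$ for all $w$.

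So there is an $m$-dimensional space $V$ of $m\times m$ matrices on which $\|A\|\le20\|A\|_2/\sqrt m$. Choose a linear map $A:\R^m\to V$ with $\|A(w)\|_2=\sqrt m\,|w|/20$ for all $w$, and put
\[
\gamma(w)=\begin{pmatrix}0&A(w)\\A(w)^{T}&0\end{pmatrix}.
\]
Then $\|\gamma(w)\|\le|w|$ and $\tr\gamma(w)=0$. By polarization, $\tr(\gamma(w)\gamma(w'))=2m\ip{w}{w'}/400$.
\end{proof}

We also record a crude bound on the projective norm. Write $z\in\ell_2^m\pt S_1^n$ as $z=\sum_a e_a\otimes A_a$. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:crude}
\|z\|_\pi\le\sum_{a=1}^m\|A_a\|_{S_1}\le\sqrt n\sum_{a=1}^m\|A_a\|_2\le\sqrt{mn}\,\|z\|_2.
\end{equation}

\subsection{A tensor valued function from a keyed observable}

Fix an $\alpha$-observable $\gamma$ with parameters $(m,N)$, and let $n=N^k$. For $S\subseteq[k]$, let $\Gamma_S(w)$ be the $k$-fold tensor product whose $i$'th factor is $\gamma(w)$ if $i\in S$ and $I_N$ otherwise. The trace is multiplicative over tensor factors, so
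\begin{equation}\label{eq:orth}
\tr\big(\Gamma_S(w)\Gamma_{S'}(w')\big)=
\begin{cases}
n\big(\alpha\ip{w}{w'}\big)^{|S|}&\text{if }S=S',\\
0&\text{otherwise.}
\end{cases}
\end{equation}

From now on, expectations over $w$ are with respect to the uniform distribution on the unit vectors $\{\pm m^{-1/2}\}^m$. For a message $x\in\{\pm1\}^k$, write $x_S=\prod_{i\in S}x_i$ and define
\[
\rho_x(w)=\frac1n\bigotimes_{i=1}^k\big(I_N+x_i\gamma(w)\big)=\frac1n\sum_{S\subseteq[k]}x_S\,\Gamma_S(w),
\qquad
F(x)=\E_w\big[w\otimes\rho_x(w)\big].
\]
The Fourier expansion of $F:\{\pm1\}^k\to\ell_2^m\pt S_1^n$ is
\[
F(x)=\sum_{S\subseteq[k]}x_S\widehat F(S),\qquad\widehat F(S)=\frac1n\E_w\big[w\otimes\Gamma_S(w)\big].
\]
We put $z_i=\widehat F(\{i\})$.

\begin{claim}\label{cla:ball}
$\|F(x)\|_\pi\le1$ for every $x$.
\end{claim}

\begin{proof}
For a unit vector $w$, each factor $I_N+x_i\gamma(w)$ is positive semidefinite and has trace $N$. Hence $\rho_x(w)$ is positive semidefinite with trace $1$, and so $\|\rho_x(w)\|_{S_1}=1$. Thus $F(x)$ is an average of elementary tensors of norm $1$.
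\end{proof}

\begin{claim}\label{cla:decode}
There are functionals $T_i$ of norm at most $1$ with $T_i(z_j)=\alpha\delta_{ij}$.
\end{claim}

\begin{proof}
For $v\in\R^m$ and $A\in S_1^n$ let $T_i(v\otimes A)=\tr(\Gamma_{\{i\}}(v)A)$. This is bilinear in $(v,A)$, because only one factor of $\Gamma_{\{i\}}(v)$ depends on $v$. Its absolute value is at most $\|\gamma(v)\|\|A\|_{S_1}\le|v|\|A\|_{S_1}$, so $\|T_i\|\le1$. By \eqref{eq:orth},
\[
T_i(z_j)=\frac1n\E_w\tr\big(\Gamma_{\{i\}}(w)\Gamma_{\{j\}}(w)\big)=\alpha\delta_{ij}.\qedhere
\]
\end{proof}

\subsection{A Fourier inequality for the remaining levels}

It remains to show that $F$ is close to its first level. This is the step where the randomness of the key is used.

\begin{lem}\label{lem:tail}
If $m\ge2k^2$, then for every $x\in\{\pm1\}^k$,
\[
\Big\|F(x)-\sum_{i=1}^k x_iz_i\Big\|_\pi\le\sqrt{\frac{2k^3}{m}}.
\]
\end{lem}

\begin{proof}
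Let $w,w'$ be independent keys and put $t=\ip{w}{w'}$. Then $t$ is an average of $m$ independent signs. Its odd moments vanish, and comparison with a Gaussian gives
\[
\E[t^{2r}]\le\frac{(2r-1)!!}{m^r}.
\]
By \eqref{eq:orth}, the Euclidean inner product of two Fourier coefficients is
\[
\big\langle\widehat F(S),\widehat F(S')\big\rangle
=\frac1{n^2}\E_{w,w'}\Big[\ip{w}{w'}\tr\big(\Gamma_S(w)\Gamma_{S'}(w')\big)\Big]
=\delta_{SS'}\,\frac{\alpha^{|S|}}{n}\E\big[t^{|S|+1}\big].
\]
So the coefficients are pairwise orthogonal, and $\widehat F(S)=0$ whenever $|S|$ is even (including $S=\emptyset$). The tensor $R=F(x)-\sum_i x_iz_i$ therefore involves only the sets of size $2r-1$ with $r\ge2$. Using \eqref{eq:crude} and $\alpha\le1$, we obtain
\[
\|R\|_\pi^2\le mn\|R\|_2^2
\le m\sum_{r\ge2}\binom{k}{2r-1}\frac{(2r-1)!!}{m^r}
\le\sum_{r\ge2}\frac{k^{2r-1}}{m^{r-1}}
=k\sum_{r\ge2}\Big(\frac{k^2}{m}\Big)^{r-1}
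\le\frac{2k^3}{m}.
\]
The third inequality uses $\binom{k}{j}\,j!!\le k^j$, and the last one uses $k^2/m\le1/2$.
\end{proof}

\subsection{Failure of cotype}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We may assume that $k\ge2$ and $\eps\le1$. Let $m=\lceil2k^3/\eps^2\rceil$. By Claims~\ref{cla:ball} and~\ref{cla:decode} and Lemma~\ref{lem:tail}, an $\alpha$-observable with parameters $(m,N)$ gives an $(\alpha,\eps)$-linear code of dimension $k$ in $\ell_2^m\pt S_1^{N^k}$. By Lemma~\ref{lem:cube}, this space has a subspace that is $(1+\eps)/\alpha$-isomorphic to $\ell_\infty^k$. It embeds isometrically in $\ell_2^n\pt\ell_2^n\pt\ell_2^n$ for every $n\ge\max\{m,N^k\}$, and hence in $\ell_2\pt\ell_2\pt\ell_2$.

The first observable of Lemma~\ref{lem:obs} has $\alpha=1$, which gives the first assertion. For the last assertion, take $\eps=1$ and the second observable. Then $m=2k^3\ge16$, $N^k=(4k^3)^k\ge m$, and $(1+\eps)/\alpha=800$.
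\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:type}]
An infinite-dimensional space of nontrivial type contains uniformly complemented, uniformly isomorphic copies of the spaces $\ell_2^n$ \cite{FT79,Pis82}. That is, there is a constant $C$ such that for every $n$ and every $j\in\{1,2,3\}$ there are operators $A_j:\ell_2^n\to X_j$ and $B_j:X_j\to\ell_2^n$ with $B_jA_j=I$ and $\|A_j\|\|B_j\|\le C$. The operator $B_1\otimes B_2\otimes B_3$ is a left inverse of $A_1\otimes A_2\otimes A_3$. So $\ell_2^n\pt\ell_2^n\pt\ell_2^n$ embeds in $X_1\pt X_2\pt X_3$ with distortion at most $C^3$, and Theorem~\ref{thm:three} applies.
\end{proof}

\section{Cubes in Products with One Hilbert Factor}\label{sec:two}

In this section we prove Theorem~\ref{thm:two}. For the rest of the paper fix $p\in(1,2)$ and put $\theta=2/p-1>0$. The assumption $p<2$ enters through the following lemma, which gives a gain for matrices with small entries.

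\begin{lem}\label{lem:flat}
Let $M$ be a matrix with $\|M\|\le1$ whose entries are at most $\eta$ in absolute value. Then $|\ip{a}{Ma'}|\le\eta^\theta\|a\|_p\|a'\|_p$ for all $a,a'$.
\end{lem}

\begin{proof}
The matrix has norm at most $\eta$ from $\ell_1$ to $\ell_\infty$, and at most $1$ from $\ell_2$ to $\ell_2$. Apply the Riesz--Thorin theorem with $1/p=\theta+(1-\theta)/2$.
\end{proof}

We will also use L\'evy's inequality \cite{MS86}. If $v$ is uniform on the unit sphere of $\R^n$ and $g$ is $2$-Lipschitz, then
\begin{equation}\label{eq:levy}
\Pr\big[\,|g(v)-\E g|>t\,\big]\le Ce^{-cnt^2}
\end{equation}
for absolute constants $C,c>0$.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix $k$. For each $x\in\{\pm1\}^k$ choose an independent, uniformly random orthonormal basis $(b^x_j)_{j\le n}$ of $\R^n$. By \eqref{eq:levy} and a union bound, for all large $n$ there is a choice such that
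\[
|\ip{b^x_j}{b^{x'}_{j'}}|\le n^{-1/4}\qquad\text{for all }x\ne x'\text{ and all }j,j'.
\]
We take $n$ so large that also $4^kn^{-\theta/4}\le3$.

Define a linear map $Q:\ell_p^{2^kn}\to\R^k\otimes\R^n$ by $Qa=\sum_{x,j}a_{x,j}\,x\otimes b_j^x$. It is onto, because the sign vectors span $\R^k$. Let $Y_k$ be $\R^k\otimes\R^n$ with the quotient norm $\|y\|=\min\{\|a\|_p:Qa=y\}$. Then $\|x\otimes b_j^x\|\le1$ for all $x,j$.

Write $y\in Y_k$ as $\sum_i e_i\otimes y_i$ with $y_i\in\R^n$. If $y=Qa$, then $y_i=\sum_{x,j}x_ia_{x,j}b_j^x$. Expand $|y_i|^2$ as a sum over pairs $(x,x')$. The pairs with $x=x'$ contribute $\|a\|_2^2\le\|a\|_p^2$ in total. For $x\ne x'$ the matrix $(\ip{b^x_j}{b^{x'}_{j'}})_{j,j'}$ is orthogonal, so by Lemma~\ref{lem:flat} each such pair contributes at most $n^{-\theta/4}\|a\|_p^2$. Hence $|y_i|^2\le4\|a\|_p^2$, and so $|y_i|\le2\|y\|$. It follows that
\[
T_i(h\otimes y)=\tfrac12\ip{h}{y_i}
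\]
defines a functional of norm at most $1$ on $\ell_2^n\pt Y_k$.

Now put
\[
F(x)=\frac1n\sum_{j=1}^n b_j^x\otimes(x\otimes b_j^x),\qquad z_i=\frac1n\sum_{j=1}^n e_j\otimes(e_i\otimes e_j).
\]
Clearly $\|F(x)\|_\pi\le1$ and $T_i(z_{i'})=\frac12\delta_{ii'}$. Since $\sum_j b_j^x\otimes b_j^x=\sum_j e_j\otimes e_j$ for every $x$, we have $F(x)=\sum_i x_iz_i$. This is a $(\frac12,0)$-linear code, so $\ell_2^n\pt Y_k$ has a subspace that is $2$-isomorphic to $\ell_\infty^k$.

Finally, let $Y$ be the $\ell_p$-sum of the spaces $Y_k$. It is a quotient of $\ell_p$, and each $Y_k$ is $1$-complemented in it. Thus $\ell_2\pt Y$ contains a $2$-isomorphic copy of $\ell_\infty^k$ for every $k$.
\end{proof}

\section{Arbitrary Separable Spaces in Products of Two Factors}\label{sec:universal}

In this section we prove Theorem~\ref{thm:universal}. We construct quotients $X,Y$ of $\ell_p$ and linear maps
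\begin{equation}\label{eq:goal}
J:E\to X\pt Y,\qquad B:X\pt Y\to E,\qquad\text{with}\quad\|J\|\le1,\quad\|B\|\le1+\eps,\quad BJ=\mathrm{id}_E.
\end{equation}
This suffices. Indeed, $J$ is then an embedding with distortion at most $1+\eps$, and $JB$ is a projection onto its range. The $\ell_p$-sum $W$ of $X$ and $Y$ is a quotient of $\ell_p$, and $X\pt Y$ is $1$-complemented in $W\pt W$.

We may assume that $E\ne\{0\}$. Let $E_0$ be a countable dense $\mathbb Q$-linear subspace of $E$. Let $\xi_1,\xi_2,\dots$ be a sequence that lists all the vectors $\xi/\|\xi\|$ with $0\ne\xi\in E_0$.

\subsection{The generators}

Let $N$ be a large integer. For $l\ge1$ put $n_l=2^lN$ and $H_l=\R^{n_l}$. Let $H$ be the algebraic direct sum of the $H_l$, with its natural inner product. Let $\Sigma_l$ be the operator on $H_l\oplus H_{l+1}$ that acts as $1$ on $H_l$ and as $-\frac12$ on $H_{l+1}$. Note that $\|\Sigma_l\|=1$ and $\tr\Sigma_l=0$.

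Choose the following orthonormal bases uniformly and independently: a basis $(b_j^{l,m})_j$ of $H_l$ for each $1\le m\le l$, and a basis $(f_j^l)_j$ of $H_l\oplus H_{l+1}$ for each $l$. From these we form lists of vectors, which we call \emph{blocks}.
\begin{enumerate}
\item The \emph{left blocks} of level $l$ lie in $H$. They are $(b_j^{l,m})_j$ for $m\le l$, and $(l\,\Sigma_lf_j^l)_j$.
\item The \emph{right blocks} of level $l$ lie in $E\otimes H$. They are $(\xi_m\otimes b_j^{l,m})_j$ and $(l\,\xi_m\otimes f_j^l)_j$ for $m\le l$.
\end{enumerate}
Level $l$ has at most $2l$ blocks on each side, and each has at most $3n_l$ vectors. We say that the blocks $(b_j^{l,m})_j$ and $(\xi_m\otimes b_j^{l,m})_j$ are \emph{matched}. All other pairs of a left block and a right block are \emph{unmatched}.

The \emph{Gram matrix} of such a pair is the matrix of inner products in $H$ that results from dropping the factors $l$ and $\xi_m$. Its operator norm is at most $1$. It is zero if the two levels differ by more than one.

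\begin{claim}\label{cla:gram}
For all large $N$, the bases can be chosen so that the following holds. For every unmatched pair whose left block has level $l$, all entries of the Gram matrix are at most $n_l^{-1/4}$ in absolute value.
\end{claim}

\begin{proof}
We need only consider right blocks of level $l-1$, $l$ or $l+1$. An entry has the form $\ip{u}{v}$, where $u$ comes from the left block and $|u|\le1$. There are three cases.
\begin{enumerate}
\item The vectors $u$ and $v$ come from different bases. Conditioned on $u$, the vector $v$ is uniform on the sphere of a subspace of dimension at least $n_l/2$.
\item $u=\Sigma_lf_j^l$ and $v=f_{j'}^l$ with $j\ne j'$. Conditioned on $f_j^l$, the vector $v$ is uniform on the sphere of a subspace of dimension $3n_l-1$.
\item $u=\Sigma_lf_j^l$ and $v=f_j^l$. The function $v\mapsto\ip{\Sigma_lv}{v}$ is $2$-Lipschitz on the sphere, and its mean is $\tr\Sigma_l/(3n_l)=0$.
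\end{enumerate}
In each case \eqref{eq:levy} shows that $|\ip{u}{v}|>n_l^{-1/4}$ with probability at most $Ce^{-c\sqrt{n_l}/2}$. There are $O(l^2n_l^2)$ entries to consider for each $l$. The sum of the failure probabilities over all $l$ tends to $0$ as $N\to\infty$.
\end{proof}

Fix such bases. Let $\mathcal G$ index the vectors of all left blocks. For a finitely supported $a\in\R^{\mathcal G}$, let $Qa\in H$ be the corresponding linear combination. Define $\mathcal G'$ and $Q'$ in the same way for the right blocks, and put
\[
X=\ell_p(\mathcal G)\big/\,\overline{\ker Q},\qquad Y=\ell_p(\mathcal G')\big/\,\overline{\ker Q'}.
\]
The rule $Qa\mapsto a+\overline{\ker Q}$ is a well-defined linear map from the span of the left blocks to $X$, and we use it to regard vectors of this span as elements of $X$. We do the same for $Y$. Every vector of a block then has norm at most $1$.

\subsection{The decoder}

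Define a bilinear map $B:H\times(E\otimes H)\to E$ by $B(h,\xi\otimes h')=\ip{h}{h'}\xi$.

\begin{lem}\label{lem:B}
For all large $N$, we have $\|B(Qa,Q'a')\|\le(1+\eps)\|a\|_p\|a'\|_p$ for all finitely supported $a,a'$.
\end{lem}

\begin{proof}
Fix $\phi\in E^*$ of norm $1$, and split $\phi(B(Qa,Q'a'))$ into a sum over pairs of blocks.

The Gram matrix of a matched pair is the identity, and each block belongs to at most one matched pair. So the matched pairs together contribute at most $\|a\|_2\|a'\|_2\le\|a\|_p\|a'\|_p$.

Consider an unmatched pair whose left block has level $l$ and whose Gram matrix is nonzero. Its contribution is the bilinear form of the Gram matrix, times a scalar of absolute value at most $l(l+1)$. By Claim~\ref{cla:gram} and Lemma~\ref{lem:flat}, this is at most $l(l+1)n_l^{-\theta/4}\|a\|_p\|a'\|_p$. There are at most $2l\cdot6(l+1)$ such pairs. The unmatched pairs therefore contribute at most
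\[
N^{-\theta/4}\Big(\sum_{l\ge1}12\,l^2(l+1)^2\,2^{-l\theta/4}\Big)\|a\|_p\|a'\|_p.
\]
The series converges, so this is at most $\eps\|a\|_p\|a'\|_p$ for large $N$.
\end{proof}

By Lemma~\ref{lem:B}, the map $(a,a')\mapsto B(Qa,Q'a')$ extends continuously to $\ell_p(\mathcal G)\times\ell_p(\mathcal G')$. The extension vanishes when $a\in\overline{\ker Q}$ or $a'\in\overline{\ker Q'}$. It thus induces a linear map $B:X\pt Y\to E$ of norm at most $1+\eps$.

\subsection{The encoder}

For $\xi\in\spn\{\xi_1,\dots,\xi_l\}$, define
\[
J_l\xi=\frac1{n_l}\sum_{j=1}^{n_l}b_j\otimes(\xi\otimes b_j)\in X\otimes Y,
\]
where $(b_j)$ is an orthonormal basis of $H_l$. As in Section~\ref{sec:two}, this tensor does not depend on the basis. It is linear in $\xi$, and $BJ_l\xi=\xi$.

\begin{claim}\label{cla:J}
If $l\ge m$, then $\|J_l\xi_m\|_\pi\le1$ and $\|J_l\xi_m-J_{l+1}\xi_m\|_\pi\le3/l^2$.
\end{claim}

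\begin{proof}
For the first bound, compute $J_l\xi_m$ in the basis $(b_j^{l,m})_j$. This writes it as an average of tensor products of block vectors.

For the second, note that $\sum_j\Sigma_lf_j\otimes(\xi_m\otimes f_j)$ is the same for all orthonormal bases $(f_j)$ of $H_l\oplus H_{l+1}$. For the union of a basis of $H_l$ and a basis of $H_{l+1}$, it equals
\[
n_lJ_l\xi_m-\tfrac12n_{l+1}J_{l+1}\xi_m=n_l\big(J_l\xi_m-J_{l+1}\xi_m\big).
\]
For the basis $(f_j^l)_j$, it is a sum of $3n_l$ terms. Each term has norm at most $1/l^2$, because $l\,\Sigma_lf_j^l$ and $l\,\xi_m\otimes f_j^l$ are block vectors.
\end{proof}

By Claim~\ref{cla:J}, the limit $J\xi=\lim_lJ_l\xi$ exists in $X\pt Y$ for every $\xi\in\spn\{\xi_1,\xi_2,\dots\}$. It is linear in $\xi$, and it satisfies $BJ\xi=\xi$ and $\|J\xi_m\|_\pi\le1$ for all $m$. Every element of $E_0$ is a multiple of some $\xi_m$, so $\|J\xi\|_\pi\le\|\xi\|$ on $E_0$. The restriction of $J$ to $E_0$ is thus an additive contraction. It extends by continuity to an additive contraction on $E$, which is necessarily linear, and the identity $BJ=\mathrm{id}_E$ persists by continuity. This establishes \eqref{eq:goal} and proves Theorem~\ref{thm:universal}. \hfill$\Box$

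\end{document}
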